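\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\GG}{\mathcal G}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{\bf The random-cluster model \\ with cluster weight slightly below one \\ is critical at its self-dual point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $q<1$ the random-cluster model on $\mathbb Z^2$ is not positively associated, and its critical point has not been determined for any such $q$. We show that for all $q$ in an interval $(q_0,1)$ the model has a single percolation transition, located at the self-dual point $p=\sqrt q/(1+\sqrt q)$, and that this transition is sharp and continuous. We prove the same for the spin representation of the loop $O(n)$ model on the triangular lattice, as a function of the external field, for all $(n,x)$ near $(1,1)$.

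The proof is a renormalization argument around critical Bernoulli percolation. It uses no correlation inequality for the perturbed models. On the square lattice it takes as input the recently announced conformal invariance of Bernoulli bond percolation.
\end{abstract}

\section{Introduction and motivation}

A planar percolation model with a self-dual point is expected to have its phase transition at that point. Kesten \cite{K80} proved this for bond percolation. B\'alint, Camia and Meester \cite{BCM} proved it for a dependent model built on the high temperature Ising model, and they named the random-cluster model as a case in which the principle should also hold. For cluster weights $q\ge1$ this was established by Beffara and Duminil-Copin \cite{BDC}.

These proofs all rely on positive association, which fails for $q<1$. In that range it is not known whether raising $p$ makes connections more likely, so even the existence of a single threshold is in question. Comparison with Bernoulli percolation \cite{Grimmett} settles the cases $p<q/(1+q)$ and $p>1/2$. Beffara, Faipeur and Oke \cite{BFO} enlarged these two ranges, but an interval around the self-dual point remains. At the self-dual point itself, a recent preprint \cite{OAI2} proves convergence of the interface to SLE for all $0<q<1$. That theorem does not concern other values of $p$.

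The work \cite{BCM} was motivated by a renormalization group picture, in which the high temperature Ising model, and more generally the dense loop $O(1)$ model, is attracted to critical percolation (see \cite{Nienhuis,Feng}). In this picture a perturbation that respects the symmetries of the lattice and of the two colours is irrelevant, a weight per loop is marginal, and a bias between the colours is the only relevant direction. In this paper we prove a quantitative version of the picture near Bernoulli percolation and use it in place of positive association. This identifies the critical point for an interval of values $q<1$.

The method is perturbative. The interval is not explicit, and the conjecture for all $0<q<1$ remains open.

Several ideas come from earlier work. Measuring the effect of an edge by the influence of boundary conditions is due to Duminil-Copin and Manolescu \cite{DM}, who treat $q\ge1$. The link between several interfaces and Dyson's Brownian motion is due to Cardy \cite{Cardy}. Proposition \ref{rankone} refines the four-arm ratio limits of \cite{GPS,DGLZ}. Removing an interaction scale by scale is reminiscent of \cite{DGRSY}, and Lemma \ref{spin} is a three-annulus argument in the style of \cite{Simon}. For crossing estimates in perturbations of percolation without the FKG inequality, see \cite{BG}.

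\section{Main results}

The random-cluster measure on a finite set of edges of $\mathbb Z^2$ gives a configuration a weight proportional to $(p/(1-p))^{\#\text{open edges}}q^{\#\text{clusters}}$. A \emph{boundary condition} is a configuration on the remaining edges that is constant outside a finite set; this includes the free and wired conditions. A \emph{limit measure} is a weak limit of such measures along sets that exhaust the lattice, with arbitrary boundary conditions. Write $p_{sd}=\sqrt q/(1+\sqrt q)$, and let $\mathcal C$ be the cluster of the origin.

\begin{Theorem}\label{main}
There is $q_0<1$ such that the following holds for all $q\in(q_0,1)$, all $p\in(0,1)$ and every limit measure $\phi$. The constants $c,C>0$ do not depend on $p$.
\begin{itemize}
\item If $p<p_{sd}$, then $|\mathcal C|$ has an exponential tail, and
\[\phi(\diam\mathcal C\ge r)\le C\exp\big(-c(p_{sd}-p)^{1.36}\,r\big).\]
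\item If $p=p_{sd}$, there is only one limit measure. It has no infinite cluster, and the mean of $|\mathcal C|$ is infinite.
\item If $p>p_{sd}$, there is a.s.\ exactly one infinite cluster, and $\phi(|\mathcal C|=\infty)\le C(p-p_{sd})^c$.
\end{itemize}
\end{Theorem}

The second result concerns spins $\sigma_z=\pm1$ on the triangular lattice, seen as colours of hexagons. The edges between hexagons of different spin form loops. Give a configuration the weight
\begin{equation}\label{weight}
n^{\#\text{loops}}\;x^{\text{total length of the loops}}\;e^{h\sum_z\sigma_z}.
\end{equation}
For $n=1$ this is the Ising model. For $h=0$ the loops follow the loop $O(n)$ model. The spin measure is known to be positively associated when $n\ge1$ and $nx^2\le1$ \cite{DGPS}, and macroscopic loops at $h=0$ were obtained for ranges of $n\ge1$, $x\le1$ in \cite{DGPS,CGHP,GHZ}. We allow $n<1$ and $x>1$.

\begin{Theorem}\label{maintri}
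There is $t_0>0$ such that, if $|\log n|+|\log x|\le t_0$, the three conclusions of Theorem \ref{main} hold for the $(+)$-clusters under \eqref{weight}, with $h$ in the role of $p-p_{sd}$ (and $\min\{|h|,1\}$ in the bounds).
\end{Theorem}

Theorem \ref{main} uses the case $q=1$ of the preprint \cite{OAI1}, as explained in Section \ref{known}. Theorem \ref{maintri} does not depend on that preprint. We do not claim uniqueness of the limit measure away from the self-dual point.

The paper is organized as follows. Section \ref{prelim} puts the two models in one framework and proves the estimate on Bernoulli percolation that drives the argument. Section \ref{comparison} opens with an overview of the proof and contains the comparison lemmas. The theorems are proved in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Notation and definitions}

On the triangular lattice a \emph{cell} is a hexagon of side $1$, which is black if $\sigma_z=+1$ and white otherwise. On the square lattice a cell is a unit square having an edge of the lattice as a diagonal, and $\sigma_z=+1$ if that edge is open. In this case black paths are open paths, white paths are dual-open paths, and the loops are the usual medial loops, drawn with quarter circles.

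By Euler's formula, the random-cluster measure has the form \eqref{weight} with
\[n=\sqrt q,\qquad x=1,\qquad e^{2h}=\frac{p}{(1-p)\sqrt q}.\]
So we treat both models together, and put $t=|\log n|+|\log x|$. The measure with $t=h=0$ is critical Bernoulli percolation, denoted by $\PP$. Exchanging the colours turns $h$ into $-h$, so we assume $h\ge0$.

Cells are identified with their centres. For hexagons, let $G_z$ be the group generated by the rotation through $\pi/3$ about $z$ and by the exchange of colours. For squares, let $G_z$ be generated by the rotation of the loops through $\pi/2$ about $z$; this rotation exchanges the colours. In both cases $G_z$ preserves $\PP$, contains a colour-reversing element, and contains a rotation through an angle that is not a multiple of $\pi$.

Let $D(z,r)$ be the union of the cells within distance $r$ of $z$. Radii will be large, and we ignore shifts of a circle by a bounded number of cells. A \emph{leg} of an annulus is an arc of a loop that crosses it. We write $k(z;r,R)$ for the number of legs of $D(z,R)\setminus D(z,r)$.

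The cells outside $D(z,r)$ determine arcs that end on its boundary, and the cells inside join these ends in pairs. Let $\GG(z,r)$ be the $\sigma$-algebra generated by the outside cells and by this pairing. It decreases when the disc is enlarged. The event that a rectangle or an annulus is crossed by a given colour is $\GG(z,r)$-measurable whenever the disc lies in its interior.

We write $A\asymp B$ if $cB\le A\le CB$.

\subsection{Preliminary results}\label{known}

We use the Harris, BK and RSW inequalities for $\PP$, together with arm separation and quasi-multiplicativity \cite{K87,Nolin}. Let $\pi(r,R)=\PP(k(0;r,R)\ge4)$ and $\pi(R)=\pi(1,R)$.

\begin{Lemma}\label{BK}
For $1\le d\le r$ we have $\EE\, e^{k(z;r-d,r)}\le e^{Cr/d}$.
\end{Lemma}

\begin{proof}
For bounded $d$ this holds because $k\le Cr$. Otherwise cover the middle circle by $m\le Cr/d$ discs, so small that each is joined to distance $d/3$ by a white path with probability at most $e^{-3}$. The legs produce $k/2$ disjoint paths of this kind. By BK, $\EE e^k\le(\sum_{j\ge0}e^{2j-3j})^m$.
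\end{proof}

A \emph{marked annulus} is a doubly connected domain with four marked points on each boundary component, the arcs between them being coloured alternately. It is conformally equivalent to $\{e^{-T}<|z|<1\}$, with outer marked angles $\theta_1<\dots<\theta_4<\theta_1+2\pi$ and inner marked angles $\vartheta_1<\dots<\vartheta_4<\vartheta_1+2\pi$. We label them so that the arcs $(\theta_1,\theta_2)$ and $(\vartheta_1,\vartheta_2)$ are black. Say that the annulus is \emph{traversed} if all four interfaces that start on the outer boundary end on the inner one. We need three further facts.

\begin{itemize}
\item[(P1)] $\pi(r,R)=(r/R)^{5/4+o(1)}$ as $R/r\to\infty$, and $\PP(k(0;r,R)\ge6)\le C(r/R)^{5/2}$.
\item[(P2)] There is a continuous function $\Pi_T(\theta,\vartheta)$, which vanishes when two marked points meet, with the following property. Fix $\Lambda$ and consider marked lattice annuli in $D(0,\Lambda\rho)$ whose hole contains $D(0,\rho)$ and which contain a round annulus of ratio $2$ centred at $0$. As $\rho\to\infty$, the probability of being traversed differs from $\Pi_T(\theta,\vartheta)$ by $o(1)$, uniformly. In a round annulus each interface converges to SLE$_6$, until it reaches the other boundary or disconnects another marked point.
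\item[(P3)] For $t=0$, the probability that a white path crosses $D(0,1.1R)\setminus D(0,R)$ tends to $0$ as $hR^2\pi(R)\to\infty$.
\end{itemize}

Fact (P3) is Kesten's scaling relation \cite{K87,Nolin}. Facts (P1) and (P2) are standard consequences of the convergence of interfaces to SLE$_6$ and of loops to CLE$_6$. See \cite{SW} for (P1), and \cite{CN,Dub,SS} for the conformal invariance and the boundary continuity in (P2). Apart from that convergence, their derivations use only the RSW theory.

On the triangular lattice the convergence is due to Smirnov \cite{Smirnov} and to Camia and Newman \cite{CN}. On the square lattice it is the case $q=1$ of \cite[Theorem 1.1]{OAI1}: the Dobrushin interface converges to chordal SLE$_6$ in every uniformly approximated bounded Jordan domain, and the collection of all loops in the plane converges to whole-plane CLE$_6$.

\subsection{Four interfaces across an annulus}

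Put $Z(\theta)=\prod_{i<j}\sin^{1/3}\frac{\theta_j-\theta_i}2$ and $\bar\theta=\frac14\sum_j\theta_j$.

\begin{Lemma}\label{annulus}
Let $D\setminus K$ be a marked annulus, where $D$ is simply connected and $0\in K$. Let $r_D$ be the conformal radius of $D$ at $0$, let $r_K$ be the logarithmic capacity of $K$, and put $w=r_K/r_D$. Let $\theta$ and $\vartheta$ be the marked angles under the normalized maps $\varphi:D\to\{|z|<1\}$ and $\psi:\mathbb C\setminus K\to\{|z|>1\}$. There are constants $\alpha\ge0$ and $\alpha'\in\mathbb C$ such that the value of $\Pi$ for this annulus is
\begin{equation}\label{expansion}
Z(\theta)Z(\vartheta)\Big(\alpha w^{5/4}+w^2\operatorname{Re}\big(\alpha' e^{2i(\bar\theta-\bar\vartheta)}\big)\Big)+O(w^{11/5}).
\end{equation}
\end{Lemma}

\begin{proof}
\emph{Step 1: a model diffusion.} Write $c_{ji}=\cot\frac{\theta_j-\theta_i}2$. Let $P_s$ be the semigroup generated by
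\[\tfrac34\sum_j\partial_j^2+\tfrac14\sum_j\sum_{i\ne j}c_{ji}\,\partial_j,\]
killed when two points meet. It acts on bounded functions that are invariant under relabelling the points by two steps.

The identity $c_{ij}c_{ik}+c_{ji}c_{jk}+c_{ki}c_{kj}=-1$ shows that $Z$ is an eigenfunction with eigenvalue $-5/4$. Hence $P_sF=e^{-5s/4}Z\,P^Z_s(F/Z)$, where $P^Z$ is the semigroup of
\[d\theta_j=\sqrt{3/2}\,dB_j+\tfrac12\sum_{i\ne j}c_{ji}\,ds.\]
This diffusion has no collisions and is reversible for $Z^4d\theta$. Its mean $\bar\theta$ is a Brownian motion of variance $3s/8$, independent of $\theta-\bar\theta$. Since $\frac d{dy}\cot\frac y2\le-\frac12$, two solutions with the same noise and the same mean approach each other at rate at least $1$. So the motion of $\theta-\bar\theta$ has spectral gap at least $1$.

Expand a function in the modes $e^{im\bar\theta}$. The part that does not depend on $\theta-\bar\theta$ contains only even $m$, and the mode $m$ decays at rate $3m^2/16$. The remainder decays at rate at least $1$. Division by $Z$ maps $L^\infty$ into $L^2(Z^4)$. The operator $P_1^Z$ maps $L^2(Z^4)$ into $L^\infty$, by the Harnack inequality for log-concave diffusions \cite{Wang}. Therefore, in the operator norm of $L^\infty$,
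\begin{equation}\label{spectrum}
P_s=e^{-5s/4}Q_0+e^{-2s}Q_2+O(e^{-9s/4}).
\end{equation}
Here $Q_0$ and $Q_2$ are bounded projections that commute with $P_s$, onto the spans of $Z$ and of $Ze^{\pm2i\bar\theta}$.

\emph{Step 2: round annuli.} Explore the interface from $\theta_i$, using the decrease of $T$ as time. By (P2) and the spatial Markov property, $\Pi_T(\theta,\vartheta)$ is a martingale until two marked points meet. By \cite[Theorem 1.1]{Zhan} and the annulus Loewner equation, $\theta_i$ moves as $\sqrt6B$. The other $\theta_j$ have velocity $c_{ji}+O(e^{-2T})$, and the $\vartheta_j$ have velocity $O(e^{-T})$. The same holds for the inner interfaces with the roles exchanged.

Explore the eight interfaces in turn for short times, giving a share $19/80$ of the time to each outer one and $1/80$ to each inner one. As the time step tends to $0$, the marked angles converge, up to the exit from any compact set, to the diffusion with the averaged generator. Since $\Pi$ is continuous and vanishes at collisions, it is a martingale for this diffusion too.

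The limiting diffusion has a constant nondegenerate covariance. Its drift is within $O(e^{-T})$ of that of $\mathcal P_s=P_{19s/20}\otimes P_{s/20}$. By Girsanov's theorem,
\[\|\Pi_{T+s}-\mathcal P_s\Pi_T\|_\infty\le Ce^{-T}\|\Pi_T\|_\infty\qquad(T\ge1,\ 0\le s\le1).\]
As $\|\mathcal P_s\|\le Ce^{-5s/4}$, iteration gives $\|\Pi_T\|_\infty\le Ce^{-5T/4}$. The right-hand side above is thus $O(e^{-9T/4})$.

Put $Q=Q_0+Q_2$. By \eqref{spectrum}, $\mathcal P_s$ decays on the range of $(1-Q)\otimes1$ at rate at least $\frac{19}{20}\cdot\frac94+\frac1{20}\cdot\frac54=\frac{11}5$. Hence $((1-Q)\otimes1)\Pi_T=O(e^{-11T/5})$. Exchanging the time shares gives the same bound in the second variable.

By rotation invariance, $(Q\otimes Q)\Pi_T$ has the form
\[Z(\theta)Z(\vartheta)\big(A(T)+\operatorname{Re}(A'(T)e^{2i(\bar\theta-\bar\vartheta)})\big).\]
The coefficients satisfy $A(T+s)=e^{-5s/4}A(T)+O(e^{-9T/4})$ and $A'(T+s)=e^{-2s}A'(T)+O(e^{-9T/4})$. This gives \eqref{expansion} for round annuli, with $w=e^{-T}$. Positivity of $\Pi$ gives $\alpha\ge0$.

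\emph{Step 3: general annuli.} We may assume that $w$ is small. Let $\Phi$ map $D\setminus K$ onto $\{e^{-T}<|z|<1\}$, and put $\Psi=r_K\varphi(z)\psi(z)/z$. By Koebe's estimates, $\log|\Psi|$ is $O(w)$ on $\partial D$ and $\log w+O(w)$ on $\partial K$.

The function $\log(\Phi/\Psi)$ is single-valued, so its real part has the same mean on both boundary circles. Thus $T=\log(1/w)+O(w)$, and that real part is $O(w)$ everywhere. By its Laurent expansion, after a rotation of $\Phi$ the function itself is $O(w)$ on $\{2e^{-T}\le|\Phi|\le1/2\}$.

Schwarz reflection now shows that $\Phi\circ\varphi^{-1}$ and $e^T\Phi\circ\psi^{-1}$ are within $O(w)$ of the identity in $C^1$ on the unit circle. Such a change multiplies $Z$ by $1+O(w)$, and so alters \eqref{expansion} by $O(w^{9/4})$.
\end{proof}

Let $F_{y,R}$ be the indicator of a black horizontal crossing of the square with centre $y$ and side $40R$. Let $\chi_{z,\rho}$ be the indicator of a black circuit around $z$ in $D(z,\rho)\setminus D(z,\rho/2)$.

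\begin{Proposition}\label{rankone}
There is a nondecreasing function $\rho_*$ such that the following holds for large $\Lambda$ and $\rho\ge\rho_*(\Lambda)$. Let $f$ depend on the cells of $D(z,\rho)$, with $\EE f=0$. Let $F$ be $\GG(z,\Lambda\rho)$-measurable with $|F|\le1$. Write $\EE'$ for expectation given the cells outside $D(z,\Lambda\rho)$.
\begin{itemize}
\item[(a)] $\EE'[fF]=a(f)\,b(F)+O(\Lambda^{-2}\EE|f|)$. Here $a(f)$ does not depend on $\Lambda$ or $F$, and $|a(f)|\le C\EE|f|$. The factor $b(F)$ does not depend on $f$, and $|b(F)|\le C\Lambda^{-5/4}$.
\item[(b)] If $f$ is $G_z$-invariant, then $|\EE'[fF]|\le C\Lambda^{-11/5}\EE|f|$.
\item[(c)] If $R=\Lambda\rho$ and $|y-z|\le R$, then $\pi(\rho,R)$, $\EE\, b(F_{y,R})$ and $\Cov(\chi_{z,\rho},F_{y,R})$ are all $\asymp\Lambda^{-5/4}$.
\end{itemize}
\end{Proposition}

\begin{proof}
Take $z=0$. Follow outwards all the arcs that leave $D(0,\rho)$, until they return or reach radius $r_1$. Here $r_1$ is the first radius $2^i\rho$, $i\ge1$, that is reached by at most four of them. Similarly, follow inwards the arcs that enter $D(0,\Lambda\rho)$, down to the first radius $r_2=2^{-j}\Lambda\rho$, $j\ge1$, that is reached by at most four.

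By (P1), given values of $i$ and $j$ have probabilities $O(2^{-5i/2})$ and $O(2^{-5j/2})$. The event $r_1>r_2/100$ forces six legs on both sides of some dyadic radius, so it has probability $O(\Lambda^{-5/2}\log\Lambda)$. It is independent of the cells of $D(0,\rho)$ and can be absorbed in the error terms.

Fix $r_1\le r_2/100$. The two explorations are independent of each other and of the cells of $D(0,\rho)$. If one of them ends with fewer than four tips, then $F$ does not depend on those cells, and the contribution is $0$. Otherwise the unexplored region is a marked annulus $D\setminus K$ with $r_K\asymp r_1$ and $r_D\asymp r_2$.

Given the outer exploration, $F=F_0+F_1J$, where $J$ indicates that the two outer black arcs are joined and $|F_1|\le2$. Let $I$ indicate that the two inner black arcs are joined inside $K$. If the annulus is traversed, then $J=I$. If not, $J$ does not depend on the cells of $D(0,\rho)$. The contribution is therefore
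\[F_1\cdot m\cdot\PP(D\setminus K\text{ is traversed}),\qquad m=\EE[fI\mid\text{inner exploration}],\]
and $|m|\le\EE|f|$. Choose $\rho_*$ so that the error in (P2) is below $\Lambda^{-3}$, and insert \eqref{expansion}.

For (a), keep the first term and put
\begin{align*}
a(f)&=\EE\big[mZ(\vartheta)(r_K/\rho)^{5/4}\big],\\
b(F)&=\alpha\,\EE'\big[F_1Z(\theta)(\rho/r_D)^{5/4};\,r_2\ge100\rho\big].
\end{align*}
The expectations are restricted to explorations with four tips. We have $w\asymp2^{i+j}/\Lambda$. As $5/2>11/5$, the sums over $i$ and $j$ converge and give the stated bounds. The pairs with $r_1>r_2/100$ contribute $O(\Lambda^{-5/2}\log\Lambda)\EE|f|$ to the product $a(f)b(F)$.

For (b), apply to the inner exploration an element of $G_0$ with rotation angle $\omega$. Let $s=-1$ if it reverses the colours and $s=1$ otherwise. It preserves $r_K$ and $Z(\vartheta)$. It multiplies $m$ by $s$, because a colour reversal replaces $I$ by $1-I$ and $\EE f=0$. It multiplies $e^{2i\bar\vartheta}$ by $se^{2i\omega}$, because a colour reversal shifts the labels by one step. The sums of $s$ and of $e^{2i\omega}$ over $G_0$ both vanish. So both main terms of \eqref{expansion} cancel.

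For (c), write $\chi=\chi_{0,\rho}$ and $F=F_{y,R}$, and couple $\PP$ below $\PP(\cdot\mid\chi=1)$. Suppose that the lower configuration has no crossing, but has black arms from both sides of the square to $D(0,\rho/2)$. Then the upper configuration has a crossing. Arm separation thus gives $\Cov(\chi,F)\ge c\pi(\rho,R)$.

By (a) and (P1), this forces $\alpha>0$. Lemma \ref{annulus} then gives $\pi(\rho,R)\ge c\Lambda^{-5/4}$. Finally $b(F)\ge0$ since $F$ is increasing, and (a) with $f=\chi-\EE\chi$ gives the remaining bounds.
\end{proof}

\section{Comparison lemmas}\label{comparison}

\subsection{Strategy of the proof of Theorems \ref{main} and \ref{maintri}}

We measure the effect of a local function at distance $R$ by the amount its mean can be changed from outside a disc of radius $R$. For percolation this effect decays like $R^{-5/4}$. For a symmetric function it decays at least like $R^{-11/5}$.

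The number of loops of a given size near a point is a symmetric function. Since $11/5>2$, the effects of all small loops in an annulus can be summed. The loop weight can therefore be switched off in the annulus at a cost $O(t)$. This in turn shows that the two decay estimates hold at the next scale, with slightly smaller exponents. An induction over scales gives control of the model with $h=0$.

The field is not symmetric, and its effect grows with the scale. The loop weight changes the rate of growth, so it cannot simply be switched off while the field is present. Instead, we go to the scale $\ell$ at which the effect of the field has a small fixed size $\mu$. There we trade the field for a bias of order $\mu$ in favour of black circuits of size $\ell$. By Proposition \ref{rankone}(a), a single number has to be matched for this trade to be invisible from afar.

After the trade, the loop weight can be removed. The same trade applies to Bernoulli percolation, so the model can be compared with a supercritical Bernoulli model. This yields a finite size criterion.

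\subsection{Cut-offs and environments}

We split the loop weight according to position and scale. For a loop $\gamma$, let $U_s(\gamma)$ be the set of cells within distance $3s$ of $\gamma$. For $s\ge1/e$ put
\[f_{z,s}=\log n\sum_{\gamma:\ s\le\diam\gamma<es}\frac{\mathbf 1\{z\in U_s(\gamma)\}}{|U_s(\gamma)|}+\mathbf 1\{s\le1\}\,\frac{\log x}2\,N_z,\]
where $N_z$ is the number of sides of the hexagon $z$ that belong to loops. The last term is absent on the square lattice. The function $f_{z,s}$ is $G_z$-invariant and depends only on the cells of $D(z,6s+2)$.

Fix $\eta=1/100$. A \emph{cut-off} is an $\eta$-Lipschitz function $\epsilon:\mathbb C\to[0,\infty)$. It is \emph{$\ell$-thick} if each set $\{\epsilon\ge u\}$ is a union of closed discs of radius $\ell$. Define
\[H_\epsilon=\sum_z\int_{1/e}^\infty\mathbf 1\{s\ge\epsilon(z)\}\,f_{z,s}\,\frac{ds}s.\]
For $\epsilon=0$, $e^{H_\epsilon}$ is the weight \eqref{weight} with $h=0$. In general each loop contributes a fraction between $0$ and $1$ of $\log n$. The Lipschitz bound gives two properties.
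\begin{itemize}
\item[(W1)] If $\epsilon(z)\le\eta\rho$, every loop of diameter at least $\rho$ that meets $D(z,2\rho)$ has full weight. So the weights of all loops meeting this disc depend only on $\epsilon$ in $D(z,6\rho)$.
\item[(W2)] If $\epsilon(z)\ge u\ge2$, loops of diameter at most $u/2$ that meet $D(z,u)$ have no weight, and the terms with $\log x$ vanish in this disc.
\end{itemize}

A \emph{field} $V$ is a sum of local functions, called its terms. Until Section \ref{fields}, the field vanishes in the discs under consideration.

Let $\epsilon(z)\le\eta\rho$. An \emph{environment for $(z,\rho)$} is a probability measure with the following property. Given the cells outside $D(z,2\rho)$, the cells inside have law proportional to $e^{H_\epsilon+V+g}$, for some $\GG(z,\rho)$-measurable $g$ with $|g|\le1$. For $f$ depending on the cells of $D(z,\rho)$, put
\[\osc_{z,\rho}(f)=\sup|E_1f-E_2f|,\]
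the supremum being over pairs of environments. An environment for a disc is also one for each disc inside it. So $\osc$ decreases when the disc is enlarged.

\begin{Lemma}\label{phi}
Assume that each term of $V$ that involves a cell of $D(z,\rho)$ involves only cells of $D(z,2\rho)$. There are a constant $m$ and a function $\phi$ of the cells of $D(z,2\rho)$ such that, in every environment for $(z,\rho)$,
\[E[f\mid\GG(z,\rho)]=m+\phi,\qquad E|\phi|\le C\osc_{z,\rho}(f).\]
Moreover,
\begin{align}
|\Cov(f,F)|&\le C\osc_{z,\rho}(f)\,\|F\|_\infty&&\text{if $F$ is $\GG(z,\rho)$-measurable,}\label{cov1}\\
|\Cov(f,F)|&\le\osc_{z,\rho}(f)\,E|F|&&\text{if $F$ does not depend on $D(z,2\rho)$.}\label{cov2}
\end{align}
\end{Lemma}

\begin{proof}
The loops that meet $D(z,\rho)$ and leave $D(z,2\rho)$ have full weight by (W1), and their number is $\GG(z,\rho)$-measurable. So neither they nor $g$ affect the conditional expectation. It is therefore a fixed function of the cells of $D(z,2\rho)$. Let $m$ be the mean of $f$ in any one environment.

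Take an environment with $g=0$ and fixed outside cells. Changing $g$ to the sign of $\phi-E\phi$ raises the mean of $f$ by at least $\frac13E|\phi-E\phi|$. This bounds $E|\phi|$. A general $g$ costs a factor $e^2$. The two covariance bounds follow by conditioning.
\end{proof}

\begin{Lemma}\label{tails}
Let $t\le1/4$ and $\epsilon(z)\ge u\ge2$. Given the outside, let the cells of $D(z,u/10)$ have law proportional to $e^{H_\epsilon+g}$, with any $|g|\le2$. Then $E\,e^{k(z;u/20,u/10)}\le C$.
\end{Lemma}

\begin{proof}
Put $r=u/10$, $r_i=r(1-2^{-i})$ and $k_i=k(z;r_i,r)$. By (W2), every weighted loop that meets $D(z,r)$ leaves it. So, given the cells outside $D(z,r_i)$, the density of the inside with respect to $\PP$ is at most $e^{tk_i+4}$. Lemma \ref{BK} and Jensen's inequality give
\[\log Ee^{k_{i-1}}\le\tfrac14\log Ee^{k_i}+C2^i.\]
When $2^i$ is comparable to $r$, we have $k_i\le C2^i$ deterministically. Iterating down to $i=1$ gives a convergent series.
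\end{proof}

\subsection{Removing the loop weight}

We shall choose a large ratio $K$ and then a large radius $\rho_0$. All radii of environments are at least $\rho_0$.

The symbol $C^*$ stands for a constant that may depend on $K$, on $\rho_0$, and on the ratio of the largest length in the statement to $\ell$. Such a constant always multiplies $t$, which is chosen last. We assume throughout that $C^*t\le1$.

\begin{Proposition}\label{contraction}
For suitable $K$ and $\rho_0$ and all small $t$, the following holds. Let $V=0$, let $\epsilon$ be $\rho$-thick with $\epsilon(z)\le\eta\rho$, and let $f$ depend on the cells of $D(z,\rho)$. Then
\[\osc_{z,K\rho}(f)\le K^{-1.245}\osc_{z,\rho}(f).\]
If $f$ is $G_z$-invariant and $\epsilon$ is constant on $D(z,100\rho)$, the factor can be replaced by $K^{-2.1}$.
\end{Proposition}

The proof is by induction on $\rho$. In the next two lemmas we assume that the proposition holds for all radii up to $\ell/K$.

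Let $X$ be a compact set. To \emph{raise} an $\ell$-thick cut-off around $X$ at scale $\ell$ is to move along the family
\[\epsilon_u=\max\big\{\epsilon,\ \min\{u,\ \eta(2\ell-\dist(\cdot,X))\}\big\},\qquad0\le u\le\eta\ell.\]
All these cut-offs are $\ell$-thick. To \emph{clear} $X$ is to raise the cut-off and then delete the weights of all loops that meet $X$. Call a cell $y$ \emph{active} if $\dist(y,X)<2\ell$ and $\epsilon(y)<\eta\ell$.

\begin{Lemma}\label{clearing}
Let $P$ be proportional to $e^{H_\epsilon+V+g}$ on a finite set of cells that contains the $5\ell$-neighbourhood of $X$, where $|g|\le1$. For each active $y$, assume that $g$ is $\GG(y,\ell)$-measurable and that $V$ does not depend on $D(y,2\ell)$. Assume also that $V$ varies by at most $1$ when the cells of a disc of radius $\ell$ centred on $X$ are changed. Let $P'$ be obtained from $P$ by raising the cut-off, or by clearing $X$.
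\begin{itemize}
\item[(a)] If $|F|\le1$ and $F$ is $\GG(y,\ell)$-measurable for all active $y$, then $|E'F-EF|\le C^*t$.
\item[(b)] Let $\rho\ge\ell$ and $\dist(z,X)\ge10\rho$. Let $P$ be an environment for $(z,\rho)$, and let $f,\phi$ be as in Lemma \ref{phi}. Then $|E'\phi-E\phi|\le C^*t\osc_{z,\rho}(f)$ and $E'|\phi|\le C\osc_{z,\rho}(f)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $A_u=\{y:\epsilon(y)<u<\eta(2\ell-\dist(y,X))\}$. On this set $\epsilon_u=u$. For any function $\psi$ and almost every $u\ge1/e$,
\begin{equation}\label{derivative}
\frac d{du}E_u\psi=-\frac1u\sum_{y\in A_u}\Cov_u(\psi,f_{y,u}).
\end{equation}
We claim that, for the cut-off $\epsilon_u$,
\begin{equation}\label{sum}
\sum_{y\in A_u}\osc_{y,\ell}(f_{y,u})\le C^*t\,(u/\ell)^{0.1}\log(\ell/u).
\end{equation}

The loops counted by $f_{y,u}$ have diameter at least $u$, and $|U_u(\gamma)|\ge cu^2$. Apply Lemma \ref{tails} in a bounded number of discs near $y$; for bounded $u$ no estimate is needed. We find that the oscillation of $f_{y,u}$ at radius $\max\{u/\eta,\rho_0\}$ is at most $C^*tu^{-2}$.

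Let $d$ be the distance from $y$ to the complement of $A_u$, truncated to lie between $\max\{u,1\}$ and $\ell$. Use the symmetric case of Proposition \ref{contraction} up to a radius of order $d$, and the general case from there on. This gives
\[\osc_{y,\ell}(f_{y,u})\le C^*tu^{-2}(u/d)^{2.1}(d/\ell)^{1.1}=C^*t\,u^{0.1}\ell^{-1.1}d^{-1}.\]

The set $A_u$ is the difference of two sets, each a union of discs of radius $\ell$. By Kneser's inequality \cite{Kneser}, the area of the $r$-neighbourhood of a set, divided by $r^2$, is nonincreasing in $r$. Hence at most $C^*\ell d'$ cells of $A_u$ have $d\le d'$. Summing $1/d$ proves \eqref{sum}.

The right-hand side of \eqref{sum} has integral at most $C^*t$ with respect to $du/u$. For raising the cut-off, (a) now follows from \eqref{derivative} and \eqref{cov1}. For (b), note that by (W1) each $P_u$ is still an environment for $(z,\rho)$, with the original cut-off. So $E_u|\phi|\le C\osc_{z,\rho}(f)$, and we use \eqref{cov2}.

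It remains to delete the weights of the loops that meet $X$. After the raising, those with nonzero weight have diameter at least $\eta\ell/2$. Their number is at most a sum $N$ of $C^*$ leg counts as in Lemma \ref{tails}. H\"older's inequality gives $Ee^{tN}\le1+C^*t$. The density produced by the deletion differs from $1$ by at most $e^{tN}Ee^{tN}-1$, which has mean at most $C^*t$. This finishes (a).

In case (b), $N$ is determined by the cells outside $D(z,2\rho)$. Conditioning on these cells finishes the proof.
\end{proof}

We also need one particular test of the effect of $f$. Given $\epsilon$, $y$ and $R$, raise the cut-off at scale $R$ around $\{10R\le|\cdot-y|\le100R\}$. Consider the resulting model in $D(y,200R)$, with $V=0$ and a fixed boundary condition. Let $\tau_{y,R}(f)$ be the change in the mean of $f$ when this measure is tilted by $\exp(F_{y,R})$. The functional $\tau_{y,R}$ is linear. By (W1), $|\tau_{y,R}(f)|\le\osc_{y,R}(f)$.

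\begin{Lemma}\label{step}
Let $V=0$, let $\epsilon$ be $\ell$-thick, and let $\rho\ge\ell$ and $\epsilon(z)\le\eta\rho$. Let $f$ depend on $D(z,\rho)$, and put $\omega=\osc_{z,\rho}(f)$. There is a number $a$, with $|a|\le C\omega$, that depends on $\epsilon$ only through its restriction to $D(z,100\rho)$ and has the following properties. If $\Lambda=R/\rho$ is large, $\rho\ge\rho_*(\Lambda)$ and $|y-z|\le R$, then
\begin{align}
\osc_{z,R}(f)&\le C\Lambda^{-5/4}|a|+(C\Lambda^{-2}+C^*t)\,\omega,\label{M1}\\
|\tau_{y,R}(f)-\beta a|&\le(C\Lambda^{-2}+C^*t)\,\omega\quad\text{for some }\beta\asymp\Lambda^{-5/4}.\label{M2}
\end{align}
If $f$ is $G_z$-invariant and $\epsilon$ is constant on $D(z,100\rho)$, then
\begin{equation}\label{M3}
\osc_{z,R}(f)\le(C\Lambda^{-11/5}+C^*t)\,\omega.
\end{equation}
\end{Lemma}

\begin{proof}
Take an environment for $(z,R)$ and fix the cells outside $D(z,2R)$. Then $Ef=m+E\phi$. Clear $X=\{10\rho\le|\cdot-z|\le R/2\}$ at scale $\ell$. This changes $E\phi$ by at most $C^*t\omega$.

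The new density is proportional to $e^{H_{in}+H_{out}+g}$. Here $H_{out}$ depends only on the cells outside $D(z,R/3)$. The function $H_{in}$ depends only on the cells of $D(z,11\rho)$, and it is the same for all environments. Put
\[m'=\frac{\EE[\phi e^{H_{in}}]}{\EE e^{H_{in}}},\qquad\tilde f=\frac{(\phi-m')e^{H_{in}}}{\EE e^{H_{in}}},\qquad a=a(\tilde f).\]
Then $\EE\tilde f=0$, and $\EE|\tilde f|\le C\omega$ by Lemma \ref{clearing}(b). The function $\tilde f$ depends on $\epsilon$ only in $D(z,100\rho)$. In the symmetric case it is $G_z$-invariant.

Given the cells outside $D(z,R/3)$, the mean of $\phi-m'$ in the cleared model is the $\PP$-mean of $\tilde fe^g$, divided by a number in $[1/e,e]$. Proposition \ref{rankone}(a) and (b) give \eqref{M1} and \eqref{M3}.

For \eqref{M2}, clear $X=D(y,90R)\setminus D(z,10\rho)$ in the two measures that define $\tau_{y,R}$. The active cells lie in $D(y,9R)$, so the tilt $F_{y,R}$ has the required measurability. We obtain the same $\tilde f$. Now $F_{y,R}$ does not depend on the cells that enter $H_{out}$. So, up to $C^*t\omega$, the value $\tau_{y,R}(f)$ is $(e-1)\EE[\tilde fF_{y,R}]$ divided by a number in $[1,e]$. Apply Proposition \ref{rankone}(a) and (c).
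\end{proof}

\begin{proof}[Proof of Proposition \ref{contraction}]
Use \eqref{M1} and \eqref{M3} with $\ell=\rho$ and $\Lambda=K$. The constants $C$ there are absolute. Choose $K$ large, then $\rho_0\ge\rho_*(K^2)$ large, and then $t$ small. The bounds at radius $\rho$ need the proposition only at radii up to $\rho/K$. For $\rho<K\rho_0$ they do not need it at all. This completes the induction.
\end{proof}

Lemmas \ref{clearing} and \ref{step} now hold for all $\ell\ge\rho_0$. Iterating \eqref{M1} gives, for $V=0$ and every $\ell$-thick cut-off,
\begin{equation}\label{decay}
\osc_{z,R}(f)\le C(\rho/R)^{1.245}\osc_{z,\rho}(f).
\end{equation}
This holds provided that $t$ is small in terms of an upper bound for $R/\ell$. For $\epsilon=0$ it holds for all $R$. Here and after the next lemma, $c$ and $C$ may depend on $K$ and $\rho_0$.

\subsection{The effect of a single spin}

For $\epsilon=0$ and $V=0$, put $\Delta(\rho)=\osc_{z,\rho}(\sigma_z)$. This does not depend on $z$. Let $\rho_i=K^i\rho_0$, and let $a_i$ be the number given by Lemma \ref{step} for $f=\sigma_z$ and $\ell=\rho=\rho_i$.

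\begin{Lemma}\label{spin}
If $K$ was chosen large enough and $t$ is small, then for all $i$,
\[\Delta(\rho_{i+1})\ge K^{-1.26}\Delta(\rho_i),\qquad a_i\ge cK^{-0.01}\Delta(\rho_i).\]
\end{Lemma}

\begin{proof}
Write $\Delta_i=\Delta(\rho_i)$ and $\tau_i=\tau_{z,\rho_i}(\sigma_z)$. The constants in this proof do not depend on $K$. We show by induction that
\begin{equation}\label{ind}
\tau_{i+1}\ge K^{-1.26}\Delta_i.
\end{equation}
For $t=0$ we have $\Delta_0\le C\pi(\rho_0)$ and $\tau_1\ge c\pi(\rho_1)\ge cK^{-5/4}\pi(\rho_0)$. So \eqref{ind} holds strictly for $i=0$. It persists for small $t$, because only a bounded number of cells is involved.

Assume \eqref{ind}. For $\Lambda=K$, the errors in \eqref{M1} and \eqref{M2} are at most $CK^{-0.74}\tau_{i+1}$. Hence
\[a_i\asymp K^{5/4}\tau_{i+1},\qquad a_i\ge cK^{-0.01}\Delta_i,\qquad\Delta_{i+1}\le C\tau_{i+1}.\]
Now apply \eqref{M2} with $\Lambda=K^2$:
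\[\tau_{i+2}\ge cK^{-5/2}a_i-CK^{-4}\Delta_i\ge c'K^{-5/4}\Delta_{i+1}\ge K^{-1.26}\Delta_{i+1}.\]
This completes the induction. Finally, $\Delta_{i+1}\ge\tau_{i+1}$.
\end{proof}

\subsection{Weak fields}\label{fields}

Let $\mu$ be small. Let $\ell$ be one of the radii $\rho_i$, large in terms of $\mu$, and assume that
\[\lambda:=h\ell^2\Delta(\ell)\le\mu.\]
From now on $t$ is small in terms of $\mu$, while $c$ and $C$ do not depend on $\mu$. We use the lengths
\[S=10^4\ell,\qquad r=\mu^{-1/4}\ell,\qquad L=\mu^{-1.3}\ell.\]

Divide the plane into square \emph{blocks} $Q$ of side $S$, with central cells $z_Q$. Write $\chi_Q=\chi_{z_Q,\ell}$. For a finite, possibly empty, family $\mathcal Y$ of blocks, let $\epsilon_{\mathcal Y}$ be obtained by raising the zero cut-off at scale $\ell$ around the discs $D(z_Q,10\ell)$, $Q\in\mathcal Y$. Call a cell \emph{allowed} if it lies outside the discs $D(z_Q,200\ell)$, $Q\in\mathcal Y$.

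For the cut-off $\epsilon_{\mathcal Y}$, the test $\tau_Q=\tau_{z_Q,r}$ satisfies
\begin{equation}\label{charges}
\begin{aligned}
\tau_Q(\sigma_z)&\asymp\Delta(\ell)(\ell/r)^{5/4}&&\text{for allowed }z\in Q,\\
\tau_Q(\chi_Q)&\asymp(\ell/r)^{5/4}&&\text{for }Q\in\mathcal Y.
\end{aligned}
\end{equation}
The first relation follows from \eqref{M2} and Lemma \ref{spin}, since the cut-off vanishes on $D(z,100\ell)$. For the second, clear $D(z_Q,90r)$ at scale $\ell$. No active cell lies within $10\ell$ of $z_Q$. So Lemma \ref{clearing}(a) applies to $\chi_Q$, and Proposition \ref{rankone}(c) gives the claim.

Fix a constant $C_0$, large in terms of the constants in \eqref{charges}. A field is \emph{admissible} for $\mathcal Y$ if
\[V=\sum_{z\text{ allowed}}h_z\sigma_z+\sum_{Q\in\mathcal Y}s_Q\chi_Q,\qquad0\le h_z\le C_0h,\quad0\le s_Q\le C_0\mu.\]
We write $\osc^V$ for the oscillation in the model with cut-off $\epsilon_{\mathcal Y}$ and field $V$.

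\begin{Lemma}\label{weak}
Let $\mu$ be small and $V$ admissible.
\begin{itemize}
\item[(a)] For allowed $z$ and $\rho\le\ell$, $\osc^V_{z,\rho}(\sigma_z)\le C\Delta(\rho)$.
\item[(b)] Let $z$ be an allowed cell or a block centre, and let $\ell\le\rho\le R\le L$. If $f$ depends on $D(z,\rho)$, then $\osc^V_{z,R}(f)\le C(\rho/R)^{1.24}\osc^V_{z,\rho}(f)$.
\item[(c)] Let $f$ be the difference of two admissible fields whose terms lie in one block $Q$. If $\tau_Q(f)=0$, then $\osc^V_{z_Q,L}(f)\le C\mu^{2.8}$.
\end{itemize}
\end{Lemma}

\begin{proof}
Consider the terms of an admissible field that are centred in a disc of radius $\rho$, leaving out the terms $s_Q\chi_Q$ if $\rho<\ell$. Add up their oscillations at radius $\rho$. Let $\Sigma(\rho)$ be the supremum of this sum over discs and admissible fields. If (a) and (b) hold for radii up to $\rho$, then Lemma \ref{spin} gives
\begin{equation}\label{Sigma}
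\begin{aligned}
\Sigma(\rho)&\le C\mu(\rho/\ell)^{0.74}&&(\rho\le\ell),\\
\Sigma(\rho)&\le C\mu(\rho/\ell)^{0.76}\le C\mu^{0.01}&&(\ell\le\rho\le L).
\end{aligned}
\end{equation}
We prove (a) and (b) by induction on the radius, using three observations. In them, $f$ depends on $D(z,\rho)$ and $\omega=\osc^V_{z,\rho}(f)$. We write $V_\rho$ for the sum of the terms centred in $D(z,5\rho)$. Either $\rho\ge\ell$, or no term $s_Q\chi_Q$ lies in the region concerned.

\emph{Truncation.} In an environment for $(z,R)$ with $R\ge20\rho$, gradually delete some of the terms centred in $D(z,R/2)\setminus D(z,5\rho)$. Replace $f$ by $\phi$ and apply \eqref{cov2} to each term. This shows that
\begin{equation}\label{change}
\text{the mean of $f$ changes by at most }C(R/\rho)^2\Sigma(\rho)\,\omega.
\end{equation}
For $R\ge100\rho$, delete all these terms and then condition on the outside of $D(z,2R/5)$. We get
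\begin{equation}\label{trunc}
\osc^V_{z,R}(f)\le\osc^{V_\rho}_{z,R/5}(f)+C(R/\rho)^2\Sigma(\rho)\,\omega.
\end{equation}

\emph{Absorption.} Let $W$ range over the environments with zero field for $(z,20\rho)$. Let $W^V$ denote $W$ tilted by $e^V$. The derivative in $s$ of $\log E_We^{sV_\rho}$ is the mean of $V_\rho$ under $W^{sV_\rho}$, and this varies by at most $C\Sigma(\rho)$ with $W$. So, after a constant has been added to $V_\rho$,
\[u:=E_We^{V_\rho}=1+O(\Sigma(\rho)).\]
Subtract a constant from $f$ so that its mean under $W^{V_\rho}$ is at most $\omega$ in absolute value. That mean is $v/u$, where $v:=E_W[fe^{V_\rho}]=O(\omega)$. Both $u$ and $v$ are means of local functions in the model with zero field. So \eqref{decay} applies to them, and
\begin{equation}\label{absorb}
\osc^{V_\rho}_{z,R}(f)\le C(\rho/R)^{1.245}\omega\qquad(R\ge20\rho).
\end{equation}

\emph{Increments.} Define $u',v'$ in the same way for $V_{2\rho}$, with the same $f$, and let $W$ be an environment for $(z,40\rho)$. By \eqref{change}, $v'-v=O(\Sigma\omega)$, where $\Sigma=\Sigma(\rho)+\Sigma(2\rho)$. Write
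\[\frac{v'}{u'}-\frac vu=\frac{v'-v}{u'}+v\Big(\frac1{u'}-\frac1u\Big),\]
and apply \eqref{decay} to $u$, $u'$, $v$ and $v'-v$. As $W$ ranges over the environments for $(z,R)$, $R\ge40\rho$, this difference varies by at most $C\Sigma\omega(\rho/R)^{1.245}$.

Now take $f=\sigma_z$ and $\rho\le\ell$, and assume (a) up to $\rho$. Sum the increments over the radii $\rho'=2^{-j}\rho$, down to $\rho_0$. The innermost terms change the mean of $\sigma_z$ by $O(h)$, and $h\le C\mu\ell^{-0.74}$. By \eqref{Sigma} and Lemma \ref{spin}, the sum is at most
\[C\mu\sum_{\rho'}(\rho'/\ell)^{0.74}\Delta(\rho')(\rho'/\rho)^{1.245}\le C\mu\Delta(\rho).\]
Thus, as $W$ ranges over the environments for $(z,20\rho)$,
\begin{equation}\label{linear}
E_{W^{V_\rho}}\sigma_z-E_W\sigma_z\quad\text{varies by at most }C\mu\Delta(\rho).
\end{equation}

\emph{Proof of (a).} The claim is trivial for radii up to $100\rho_0$. For $100\rho\le\ell$, the bounds \eqref{trunc} and \eqref{linear} give
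\[\osc^V_{z,100\rho}(\sigma_z)\le\Delta(20\rho)+C\mu\Delta(\rho).\]
The first term is at most a fixed multiple of $\Delta(100\rho)$. Only the second term involves the constant of the induction hypothesis, and it carries a factor $\mu$. So the induction closes for small $\mu$.

\emph{Proof of (b).} By \eqref{trunc} and \eqref{absorb},
\[\osc^V_{z,K'\rho}(f)\le\big(CK'^{-1.245}+CK'^2\Sigma(\rho)\big)\,\omega.\]
Choose $K'$ large and then $\mu$ small. By \eqref{Sigma}, the factor is at most $K'^{-1.24}$. This closes the induction.

\emph{Proof of (c).} By (a), $\osc^V_{z_Q,S}(f)\le C\mu$, and the same holds with zero field. Let $V'$ consist of the terms centred in $D(z_Q,5S)$. By \eqref{trunc},
\[\osc^V_{z_Q,r}(f)\le\osc^{V'}_{z_Q,r/5}(f)+C(r/\ell)^2\mu^2.\]

Next we remove $V'$, treating each term of $f$ separately. For $\sigma_z$, first delete the terms centred outside $D(z,5\ell)$ by \eqref{change}, and then use \eqref{linear} with $\rho=\ell$. The cost is $C\mu\Delta(\ell)$. For $\chi_Q$, the bound \eqref{change} removes every term except $s_Q\chi_Q$. That term changes the mean by $O(\mu)$. Summing with the coefficients of $f$ gives
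\[\osc^{V'}_{z_Q,r/5}(f)\le\osc^0_{z_Q,r/5}(f)+C\mu^2.\]

Finally, apply Lemma \ref{step} with $\rho=S$. Since $\tau_Q(f)=0$, the bounds \eqref{M2} and \eqref{M1} give
\[\osc^0_{z_Q,r/5}(f)\le\big(C(\ell/r)^2+C^*t\big)\mu.\]
As $r/\ell=\mu^{-1/4}$, we obtain $\osc^V_{z_Q,r}(f)\le C\mu^{3/2}$. By (b), passing to radius $L$ multiplies this by $C(r/L)^{1.24}=C\mu^{1.302}$.
\end{proof}

\section{Proofs of Theorems \ref{main}--\ref{maintri}}\label{proofs}

Keep the notation of Section \ref{fields}, and put $R=\mu^{-1.36}\ell$. We first carry out the trade described in the overview.

\begin{Proposition}\label{trade}
Let $\mathcal Y$ be a family of blocks in $D(0,10R)$. Let $P$ be the model in $D(0,20R)$ with zero cut-off and any boundary condition. Its field equals $h$ on the blocks of $\mathcal Y$ and takes values in $[0,h]$ elsewhere. There are numbers $s_Q\asymp\lambda$ with the following property.

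Let $P'$ have cut-off $\epsilon_{\mathcal Y}$, with the field on each $Q\in\mathcal Y$ replaced by $s_Q\chi_Q$. If $|F|\le1$ and $F$ is $\GG(z_Q,L)$-measurable for all $Q\in\mathcal Y$, then
\[|E'F-EF|\le C\mu^{0.08}.\]
\end{Proposition}

\begin{proof}
We make three changes.

First, keeping the zero cut-off, replace the field in each $Q\in\mathcal Y$ by one that vanishes on $D(z_Q,200\ell)$ and is constant on the rest of $Q$. Choose the constant so that $\tau_Q$ of the field in $Q$ is unchanged. By \eqref{charges}, this constant is $\asymp h$. Interpolate linearly between the two fields. All intermediate fields are admissible for the empty family. By \eqref{cov1} and Lemma \ref{weak}(c), each block contributes at most $C\mu^{2.8}$ to the derivative of $EF$. There are at most $C\mu^{-2.72}$ blocks.

Second, raise the cut-off to $\epsilon_{\mathcal Y}$. The field vanishes near all active cells, so Lemma \ref{clearing}(a) bounds the cost by $C^*t$.

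Third, replace the field in each $Q\in\mathcal Y$ by $s_Q\chi_Q$. Again choose $s_Q$ so that $\tau_Q$, now computed for $\epsilon_{\mathcal Y}$, is unchanged. By \eqref{charges}, $s_Q\asymp h\ell^2\Delta(\ell)=\lambda$. The intermediate fields are admissible for $\mathcal Y$, and the cost is bounded as in the first change.
\end{proof}

Write $W(r_1,r_2)$ for the event that a white path crosses $D(0,r_2)\setminus D(0,r_1)$.

\begin{Theorem}\label{criterion}
For every $\varepsilon>0$ there are $h_0,t_0,C>0$ with the following property. If $t\le t_0$ and $0<h\le h_0$, there is $R\le Ch^{-1.36}$ such that, in $D(0,20R)$ with any boundary condition, $W(R,10R)$ has probability at most $\varepsilon$.
\end{Theorem}

\begin{proof}
Let $\mu$ be small, and let $\ell$ be the largest $\rho_i$ with $h\rho_i^2\Delta(\rho_i)\le\mu$. By Lemma \ref{spin}, $\ell$ exists and is at most a $\mu$-dependent constant times $h^{-1/0.74}$. Also $\lambda\ge\mu/K^2$. Since $\Delta\le2$, this gives $\ell\ge c(\mu/h)^{1/2}$. So $\ell$ is as large as required once $h_0$ is small.

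Apply Proposition \ref{trade} to the indicator of $W(R,10R)$, with the blocks that lie between radii $2R$ and $9R$. Then clear the annulus between radii $3R$ and $8R$ at scale $\ell$. No active cell is near a term of the field, so Lemma \ref{clearing}(a) applies.

After this, the blocks that meet $D(0,7R)\setminus D(0,4R)$ are independent. Each has the law $\PP$ tilted by $e^{s_Q\chi_Q}$. Call this product measure $\PP_s$. Then
\[P(W(R,10R))\le\PP_s(W(4R,7R))+C\mu^{0.08}.\]
The tilted law of a block is a mixture of $\PP$ and $\PP(\cdot\mid\chi_Q=1)$. By the Harris inequality, $\PP_s$ is stochastically increasing in $s$.

Now apply Proposition \ref{trade} with $t=0$ and the same $\mu$, $\ell$ and $R$. Use a field $h'$ on the blocks between radii $5R$ and $6R$, and zero field elsewhere. Let $\Delta^0$ be the function $\Delta$ for $t=0$, and choose $h'$ by $h'\ell^2\Delta^0(\ell)=c\mu$. For small $c$, the resulting coefficients satisfy $s'_Q\le s_Q$. Hence
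\[\PP_s(W(4R,7R))\le\PP_{s'}(W(4R,7R))\le\PP^{h'}(W(5.2R,5.8R))+C\mu^{0.08},\]
where $\PP^{h'}$ is Bernoulli percolation with constant field $h'$.

Since $\Delta^0(\ell)\le C\pi(\ell)$, fact (P1) and quasi-multiplicativity give
\[h'R^2\pi(R)\ge c\mu(R/\ell)^{0.74}=c\mu^{-0.0064}.\]
By (P3), the last probability tends to $0$ with $\mu$. Choose $\mu$ small, and then $h_0$ and $t_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{maintri}]
The estimates below are uniform in the volume and in the boundary condition, so they pass to limit measures. On the square lattice, $h$ has the sign of $p-p_{sd}$ and is comparable to it near $p_{sd}$.

\emph{The case $0<h\le h_0$.} Take a square grid of mesh $R$. Call a grid point bad if the translate of $W(R,10R)$ centred there occurs. Among any $m$ grid points, at least $cm$ are at mutual distances larger than $40R$. By Theorem \ref{criterion}, all $m$ points are bad with probability at most $\varepsilon^{cm}$.

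Consider a white cluster of diameter $d>25R$ and volume $v$. Every grid point within distance $R$ of it is bad. These points form a connected set of size at least $c\max\{d/R,v/R^2\}$. For small $\varepsilon$, counting connected sets gives exponential tails for $d/R$ and for $v/R^2$. After exchanging the colours, this is the first assertion.

By the Borel--Cantelli lemma, a.s.\ the white circuits around the origin have bounded diameter. So an infinite black cluster exists. It is unique, because two such clusters would be separated by an infinite white cluster.

\emph{The case $h>h_0$.} Changing one cell changes the number and the total length of the loops by a bounded amount. If $t$ is small compared with $h_0$, each cell therefore has conditional probability at least $1/2+ch_0$ of having $\sigma_z=+1$. The model dominates a fixed supercritical Bernoulli percolation, and the same conclusions follow.

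\emph{Circuits.} Let $10\rho_0\le\rho\le\ell$, where $\ell=\infty$ if $h=0$. Condition on the cells outside $D(0,20\rho)$, and let $F$ be the indicator of a white circuit around the origin between radii $\rho$ and $10\rho$. Delete the field between radii $2\rho$ and $9\rho$. By \eqref{cov1} and \eqref{Sigma}, this changes $EF$ by at most $C\mu$. Then clear the annulus between radii $4\rho$ and $7\rho$ at scale $\rho/10$, at a cost $C^*t$. By RSW, $EF\ge c$ when $\mu$ and $t$ are small.

Using this at geometrically spaced radii, the probability that a black cluster joins the origin to distance $\rho\le\ell$ is at most $C\rho^{-c}$. For $h>0$ we have $\ell\ge c(\mu/h)^{1/2}$, which gives the bound on the density of the infinite cluster. For $h=0$ there is no infinite cluster.

\emph{The case $h=0$.} By \eqref{decay}, the oscillation of every local function tends to $0$ as the radius grows. So there is only one limit measure. It is invariant under all the symmetries of the model, including those that exchange the colours. Hence a self-dual rectangle, or a rhombus on the triangular lattice, is crossed by black with probability $1/2$. It follows that the cluster of the origin reaches distance $\rho$ with probability at least $c/\rho$. Its mean size is therefore infinite.
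\end{proof}

\begin{Remark}
\emph{The Harris and BK inequalities and the RSW theory were applied only to product measures. Closeness to $q=1$ was used in two ways. It keeps the self-dual model near percolation at all scales, and it lets the near-critical model be compared with one that is monotone in its parameter. A proof for all $0<q<1$ along these lines would need a substitute for the second use, even with the scaling limit of \cite{OAI2} in hand.}
\end{Remark}

\end{document}
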